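\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fO}{\mathfrak O}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Return to equilibrium at arbitrary coupling]{Return to equilibrium at
arbitrary coupling for a quantum particle in an ideal gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a quantum particle in $\R^d$, $d\ge3$, interacting through a pair
potential with an infinite ideal Fermi gas at positive temperature. We prove
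that the system returns to equilibrium for every nonzero bounded integrable
potential and for every mass, temperature and density. The particle may be
trapped or free. In the free case the statement concerns the system as seen
from the particle, and includes thermalization of its momentum. No parameter
is assumed to be small. The proof tests the system against one added atom, in
analogy with the ergodic theory of Poisson suspensions, and shows that incoming
and outgoing atoms together generate all observables. The same method gives
return to equilibrium for the spin-boson model at all values of the coupling
and all nonzero values of the tunnelling amplitude.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A small system in contact with an infinite thermal reservoir is expected to
forget its initial state. For quantum systems this is the problem of
\emph{return to equilibrium} \cite{Ro}. Outside exactly solvable models, it
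has been approached in several ways:
\begin{itemize}
\item \emph{Scattering theory.} Robinson \cite{Ro} related the problem to
M\o ller morphisms, which compare the coupled and the free dynamics. Botvich
and Malyshev \cite{BM} proved that these are invertible for small local
perturbations of the ideal Fermi gas. Maassen \cite{Ma} treated a weakly
anharmonic oscillator in a heat bath.
\item \emph{Finite-level systems in a Bose field.} Jak\v si\'c and Pillet
\cite{JP1} proved return to equilibrium for the spin-boson model at weak
coupling. Their result was extended in \cite{BFS,DJ,FM,DK1}. K\"onenberg,
Merkli and Song \cite{KMS} allowed arbitrary coupling, provided that the
tunnelling amplitude is small.
\item \emph{Tracer particles.} De Roeck and Fr\"ohlich \cite{DF} and De Roeck
and Kupiainen \cite{DK2} proved thermalization, and also diffusion, for a
heavy lattice particle weakly coupled to a thermal field. A tracer in a Fermi
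gas was studied in \cite{JMPP}, for finite times and in the limit of high
density.
\end{itemize}

All of these results need a small parameter. For some classical systems none
is needed \cite{ET,JP2}. Does a quantum system return to equilibrium when the
coupling is not weak?

Our main example is a particle of mass $m$, with position $Q$ and momentum
$p$, immersed in an ideal Fermi gas. The formal Hamiltonian is
\begin{equation}\label{eq:formal}
\frac{p^2}{2m}+U(Q)+\sum_i\Bigl(-\frac12\Delta_{x_i}+\varphi(x_i-Q)\Bigr).
\end{equation}
The gas fills $\R^d$, and has inverse temperature $\beta\in(0,\infty)$ and
chemical potential $\mu\in\R$. We consider two cases:
\begin{itemize}
\item[(F)] The particle is \emph{free}: $U=0$.
\item[(T)] The particle is \emph{trapped}: $U$ is continuous and
$C^{-1}|x|^{\alpha}-C\le U(x)\le C(1+|x|)^{C}$ for some $\alpha,C>0$.
\end{itemize}
In Section~\ref{sec:prelim} we recall how \eqref{eq:formal} defines a dynamics
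$\tau$ on a von Neumann algebra $\fM$. The normal states of $\fM$ describe an
arbitrary state of the particle together with a local disturbance of the
thermal gas. The algebra of \emph{observables} $\fO\subset\fM$ consists of the
elements which are even in the Fermi fields. In case (F) we keep only those
built from $p$ and from the gas as seen from the particle. In both cases $\fO$
carries an equilibrium (KMS) state $\omega$.

We prove the following theorem:

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $m>0$, and let $\varphi\in L^1(\R^d)\cap L^\infty(\R^d)$ be
real and nonzero. In both cases \textup{(F)} and \textup{(T)},
\[
\lim_{|t|\to\infty}\nu(\tau_t(A))=\omega(A)
\]
for every normal state $\nu$ of $\fM$ and every $A\in\fO$.
\end{theorem}

In particular, the momentum distribution of the particle converges to the
equilibrium one. The potential may be strongly attractive, and no condition of
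Fermi golden rule type is imposed.

The step of adding one particle is suggested by Meyerovitch's work on Poisson suspensions \cite{Me}.
He studies the classical ideal gas $T_*$ over a transformation $T$ by adding
one distinguished particle. The map $(x,\zeta)\mapsto\zeta\cup\{x\}$
intertwines the product $T\times T_*$ with $T_*$. It therefore turns an
equivariant structure on the gas into an invariant set of the product, and a
spectral argument shows that such sets are trivial.

In our setting a particle is added by a creation operator. Because of the
interaction there are two ways to do this equivariantly: the added atom may be
prescribed in the remote past or in the remote future. This gives an incoming
operator $a_-^*(f)$ and an outgoing operator $a_+^*(f)$. We show by a spectral
argument that if mixing fails, then some nonconstant observable is unaffected
by adding an atom in either way. Our main technical result excludes this:

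\begin{theorem}\label{thm:generate}
Under the assumptions of Theorem~\ref{thm:main}, the operators $a^*_+(f)$ and
$a^*_-(f)$, with $f$ a Schwartz function, together generate $\fM$.
\end{theorem}

The scattering approach of \cite{BM,Ma} proves that one of the two families
generates the algebra by itself, and that is where smallness enters. We neither
need nor prove this.

The method also applies to the best studied case of the problem. The spin-boson
model has the formal Hamiltonian
\begin{equation}\label{eq:sb}
\varepsilon\sigma_z+\delta\sigma_x+d\Gamma(|k|)+\sigma_z\otimes B(g),
\end{equation}
where $B(g)$ is the field operator of a massless Bose field on $\R^3$.

\begin{theorem}\label{thm:sb}
Let $\varepsilon\in\R$, $\delta\in\R\setminus\{0\}$ and
$(1+|k|^{-1/2})g\in L^2(\R^3)$. Suppose that the spectral density
$I(r)=r^2\int_{S^2}|g(re)|^2\,de$ is continuous and positive on $(0,\infty)$.
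Then at every positive temperature, every normal state of the spin-boson model
converges to the KMS state as $|t|\to\infty$.
\end{theorem}

The sizes of $g$ and $\delta$ are unrestricted, and sub-Ohmic, Ohmic and
super-Ohmic reservoirs are all allowed. To our knowledge,
Theorems~\ref{thm:main} and \ref{thm:sb} are the first results on these models
that hold without a small parameter.

Three further ideas are taken from earlier work. The operators $a^*_\pm(f)$ are
the usual asymptotic fields, constructed by Cook's method as in \cite{HK}.
Recovering an interaction from the scattering of fast particles is the method
of Enss and Weder \cite{EW}. Our criterion for mixing is modelled on the
theorem of Rokhlin and Sinai \cite{RS} that the remote past and the remote
future of a finite-valued stationary process coincide.

Section~\ref{sec:prelim} contains the definitions and the background we need.
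Section~\ref{sec:criterion} proves the criterion for mixing. In
Section~\ref{sec:add} we construct $a_\pm^*(f)$ and deduce
Theorem~\ref{thm:main} from Theorem~\ref{thm:generate}, which is proved in
Section~\ref{sec:fast}. Section~\ref{sec:sb} treats the spin-boson model, and
Section~\ref{sec:discussion} discusses the limits of the method.

\section{Preliminaries}\label{sec:prelim}

The material in this section is standard. Inner products are antilinear in the
first variable. The letter $N$ denotes the number operator of a Fock space,
possibly tensored with an identity. A vector is \emph{finite} if it lies in the
range of $1_{\{N\le j\}}$ for some $j$.

\subsection{A criterion for self-adjointness}
The following is a form of Carleman's criterion for Jacobi matrices.

\begin{lemma}\label{lem:carleman}
Let $A$ be a self-adjoint operator commuting with $N$. Let $V$ be a symmetric
operator on the finite vectors which changes $N$ by at most $2$ and satisfies
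$\|V\eta\|\le C\|(N+1)\eta\|$. Then $A+V$ is essentially self-adjoint on the
finite vectors in $D(A)$.
\end{lemma}

\begin{proof}
Suppose that $(A+V)^*\xi=\pm i\xi$, and put $\xi_j=1_{\{N\le j\}}\xi$. Testing
against vectors of $D(A)$ in the range of $1_{\{N\le j\}}$ shows that
$\xi_j\in D(A)$. Testing against $\xi_j$ gives
\[
\|\xi_j\|^2=|\im\langle V\xi_j,\xi-\xi_j\rangle|
\le C'(j+1)\,\|1_{\{|N-j|\le2\}}\xi\|^2 .
\]
Hence $\sum_j\|\xi_j\|^2/(j+1)<\infty$, and so $\xi=0$.
\end{proof}

\subsection{The ideal Fermi gas}
On $\mathfrak h=L^2(\R^d)$ let $h=-\frac12\Delta-\mu$ and
$n=(1+e^{\beta h})^{-1}$. We write
\[
f_t=e^{-ith}f,\qquad f^k(x)=e^{ik\cdot x}f(x),\qquad
\varphi_q(x)=\varphi(x-q).
\]
For $f$ in the Schwartz space $\mathcal S$ we have the dispersive estimate
\begin{equation}\label{eq:disp}
\|f_t\|_\infty\le C_f(1+|t|)^{-d/2}.
\end{equation}

We use the Araki--Wyss representation; see \cite[Chapter 17]{DG}. Let $\cF$ be
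the fermionic Fock space over $\mathfrak h\oplus\mathfrak h$, with vacuum
$\Omega$ and annihilation operators $b,c$ for the two summands. The fields
\[
a(f)=b(\sqrt{1-n}\,f)+c^*(\sqrt n\,\bar f)
\]
satisfy the canonical anticommutation relations, and $\|a(f)\|=\|f\|$. They
generate a factor $\fR$, for which $\Omega$ is cyclic and separating. With
$L_G=d\Gamma(h\oplus(-h))$ we have
$e^{itL_G}a(f)e^{-itL_G}=a(f_{-t})$, and $\Omega$ defines the KMS state of this
dynamics. The modular conjugation $J_G$ and the spatial translations $S_y$
commute with $N$. Modes of high momentum are empty:
\begin{equation}\label{eq:empty}
a(f^k)\to0\quad\text{strongly as }|k|\to\infty.
\end{equation}
Indeed, $f^k\to0$ weakly and $\|\sqrt n f^k\|\to0$.

For a self-adjoint operator $T$ of finite rank on $\mathfrak h$, and an
orthonormal basis $(e_i)$ of its range, put
\[
V(T)=\sum_{i,j}\langle e_i,Te_j\rangle\,a^*(e_i)a(e_j)-\Tr(nT)\in\fR .
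\]
Normal ordering in $b$ and $c$ writes $V(T)$ as a sum of three terms: the
second quantization of an operator of norm at most $\|T\|$, a pair creation
operator with kernel $\sqrt{1-n}\,T\sqrt n$, and the adjoint of the latter.
This expression defines $V(T)$ on finite vectors whenever $T$ is bounded and
self-adjoint and $T\sqrt n$ is Hilbert--Schmidt. It applies to multiplication
by $\varphi$, and gives
\begin{equation}\label{eq:Vbound}
\|V(\varphi)\eta\|\le C(\|\varphi\|_\infty+\|\varphi\|_2)\,\|(N+1)\eta\|.
\end{equation}
Up to a constant, $V(\varphi)$ is $\int\varphi(x)a^*(x)a(x)\,dx$. It is
essentially self-adjoint by Lemma~\ref{lem:carleman}.

\begin{lemma}\label{lem:V}
The operator $V(\varphi)$ is affiliated with $\fR$, it satisfies
$[V(\varphi),a^*(f)]=a^*(\varphi f)$ on finite vectors, and
$\|e^{-\beta V(\varphi)/2}\Omega\|<\infty$.
\end{lemma}

\begin{proof}
Let $\Pi_j\uparrow1$ be projections of finite rank, and put
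$T_j=|\varphi|^{1/2}\Pi_j\operatorname{sgn}(\varphi)\Pi_j|\varphi|^{1/2}$. Then
$T_j\to\varphi$ strongly. Since $|\varphi|^{1/2}\sqrt n$ is Hilbert--Schmidt,
$T_j\sqrt n\to\varphi\sqrt n$ in Hilbert--Schmidt norm. So
$V(T_j)\to V(\varphi)$ on finite vectors, and hence in the strong resolvent
sense. This gives the first two claims. For the third,
\begin{align*}
\langle\Omega,e^{-\beta V(T_j)}\Omega\rangle
&=e^{\beta\Tr(nT_j)}\det\bigl(1+\sqrt n\,(e^{-\beta T_j}-1)\sqrt n\bigr)\\
&\le\exp\Tr\bigl(\sqrt n\,(e^{-\beta T_j}-1+\beta T_j)\sqrt n\bigr)
\le\exp\bigl(C\|T_j\sqrt n\|_{\mathrm{HS}}^2\bigr).
\end{align*}
The right-hand side is bounded in $j$, and Fatou's lemma applies.
\end{proof}

\subsection{The coupled dynamics}
Let $\cH=L^2(\R^d)\otimes\cF=L^2(\R^d;\cF)$ and
$\fM=\mathcal B(L^2(\R^d))\bar\otimes\fR$. The algebra $\fM$ is a factor. If
$q\mapsto f_q\in\mathfrak h$ is bounded and continuous, we write $a^*(f_Q)$ for
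the operator on $\cH$ which acts as $a^*(f_q)$ in the fibre over $q$. Its norm
is $\sup_q\|f_q\|$. Put
\[
H_P=\frac{p^2}{2m}+U(Q),\qquad H_0=H_P+L_G,\qquad
V=\int^\oplus V(\varphi_q)\,dq,\qquad H=H_0+V .
\]
By Lemma~\ref{lem:carleman}, $H$ is essentially self-adjoint on the finite
vectors in $D(H_0)$. By the Trotter formula, $\tau_t(A)=e^{itH}Ae^{-itH}$
preserves $\fM$. Let $\Gamma_t=e^{itH}e^{-itH_0}$. Since $H_0$ commutes with
$N$, Duhamel's formula and \eqref{eq:Vbound} give
\begin{equation}\label{eq:Gamma}
\|(\Gamma_t-1)\psi\|\le C|t|\,\|(N+1)\psi\|
\qquad\text{for finite }\psi.
\end{equation}

In case (T) let $\fM_0=\fM$. In case (F) let $\fM_0$ be the von Neumann algebra
generated by the operators $e^{iy\cdot p}$ and the relative fields
$a(f(\cdot-Q))$. It is normalized by $e^{itH_0}$ and $V$ is affiliated with it,
so it is $\tau$-invariant. In both cases we define $\fO$ as the algebra of
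elements of $\fM_0$ that commute with $(-1)^N$. It is $\tau$-invariant too.

\subsection{Equilibrium states}\label{sec:kms}
We use the following result of Derezi\'nski, Jak\v si\'c and Pillet
\cite[Section 5]{DJP}. Let a von Neumann algebra be given in standard form,
with conjugation $J$. Let $\Omega_0$ be the vector of a faithful normal KMS
state of a dynamics with standard Liouvillian $L_0$, and let $V$ be
self-adjoint and affiliated with the algebra. Suppose that $L_0+V$ and
$L_0+V-JVJ$ are essentially self-adjoint on the intersections of the domains
of their summands, and that $\|e^{-\beta V/2}\Omega_0\|<\infty$. Then the
dynamics implemented by $e^{it(L_0+V)}$ has a faithful normal KMS state, given
by normalizing the vector $e^{-\beta(L_0+V)/2}\Omega_0$.

We apply this to $\fM_0$ with the dynamics implemented by $e^{itH_0}$. In case
(T) the operator $e^{-\beta H_P}$ is of trace class. The unperturbed state is
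the product of the corresponding Gibbs state with the state of $\Omega$, in the
usual standard form on $L^2\otimes\overline{L^2}\otimes\cF$.

In case (F), $\fM_0$ is the crossed product of $\fR$ by the translations. By
the theory of dual weights \cite[Section X.1]{Ta}, it is in standard form on
$\cH$, with $(J\xi)(q)=S_qJ_G\,\xi(-q)$, and the dual weight has modular
operator $e^{-\beta L_G}$. The operator $p$ is affiliated with the centralizer
of this weight. Perturbing the weight by $e^{-\beta p^2/2m}$ makes it finite.
After normalization it becomes the unperturbed KMS state, with
\[
\Omega_0=\gamma\otimes\Omega,\qquad
\hat\gamma(k)=\mathrm{const}\cdot e^{-\beta|k|^2/4m},\qquad
L_0=L_G+\frac{p^2-Jp^2J}{2m}.
\]

In both cases $J$ and $L_0$ commute with $N$. The hypotheses of the quoted
result therefore follow from Lemmas~\ref{lem:carleman} and \ref{lem:V}, and the
Trotter formula identifies the perturbed dynamics with $\tau$. We obtain a
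faithful normal $\tau$-invariant state $\omega$ on $\fM_0$, and hence on $\fO$.

\section{A criterion for mixing}\label{sec:criterion}

In this section $\fM$ is any factor with a $W^*$-dynamics $\tau$, and
$\fO\subset\fM$ is a $\tau$-invariant von Neumann subalgebra with a faithful
normal invariant state $\omega$. Let $\cX_+$ and $\cX_-$ be subsets of $\fM$
which are closed under taking adjoints. We assume that for all $A$ in a weakly
dense $*$-subalgebra of $\fO$,
\begin{equation}\label{eq:comm}
\lim_{t\to\pm\infty}\|[\tau_t(A),X]\|=0\qquad\text{for every }X\in\cX_\pm .
\end{equation}

\begin{prop}\label{prop:criterion}
Assume \eqref{eq:comm}.
\begin{itemize}
\item[(a)] Every $\tau$-invariant element of $\fO$ commutes with
$\cX_+\cup\cX_-$.
\item[(b)] If $\cX_+\cup\cX_-$ generates $\fM$, then
$\tau_t(A)\to\omega(A)1$ $\sigma$-weakly as $|t|\to\infty$, for every
$A\in\fO$.
\end{itemize}
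\end{prop}

\begin{proof}
Let $\Omega_\omega$ be the GNS vector of $(\fO,\omega)$, and let $e^{itL}$ be
the unitary group defined by $e^{itL}A\Omega_\omega=\tau_t(A)\Omega_\omega$.
Fix an ultrafilter on $\R$ which converges to $+\infty$. Along it, define the
$\sigma$-weak and weak limits
\[
\Psi_\pm(A)=\lim\tau_{\pm t}(A)\in\fO,\qquad G=\lim e^{itL}.
\]
Then $\Psi_+(A)\Omega_\omega=GA\Omega_\omega$ and
$\Psi_-(A)\Omega_\omega=G^*A\Omega_\omega$. Since $\Omega_\omega$ is
separating, the contractions $\Psi_\pm$ are strongly continuous on bounded
sets. By \eqref{eq:comm} and Kaplansky's density theorem, $\Psi_\pm(A)$
commutes with $\cX_\pm$ for every $A\in\fO$. This proves (a), because an
invariant element is fixed by both maps.

The operator $G$ belongs to the abelian von Neumann algebra generated by the
group $e^{itL}$, so $G^*G=GG^*$. Hence
\[
\Psi_-(\Psi_+(A))=\Psi_+(\Psi_-(A)).
\]
The left-hand side commutes with $\cX_-$, and the right-hand side with $\cX_+$.
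Under the hypothesis of (b), this element is central in $\fM$. It is therefore
a scalar, necessarily $\omega(A)$.

If $\omega(A)=0$, we get $G^*GA\Omega_\omega=GG^*A\Omega_\omega=0$. So
$GA\Omega_\omega=G^*A\Omega_\omega=0$, that is, $\Psi_\pm(A)=0$. As the
ultrafilter was arbitrary, (b) follows.
\end{proof}

\section{Adding one atom to the gas}\label{sec:add}

We return to the model \eqref{eq:formal}. For $f\in\mathcal S$, the operator
$a^*(f)$ preserves the finite vectors in $D(H_0)$, and on them
\[
[H,a^*(f)]=a^*(hf)+a^*(\varphi_Qf).
\]
The right-hand side is bounded. It follows that
\[
\frac{d}{dt}\,\tau_t(a^*(f_t))=i\,\tau_t(a^*(\varphi_Qf_t))
\]
in the weak sense. The norm of this derivative is at most
$\|\varphi\|_2\|f_t\|_\infty$, which is integrable by \eqref{eq:disp} because
$d\ge3$. So the following limits exist in norm:
\begin{equation}\label{eq:asym}
a^*_\pm(f):=\lim_{t\to\pm\infty}\tau_t(a^*(f_t))
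=a^*(f)+i\int_0^{\pm\infty}\tau_t(a^*(\varphi_Qf_t))\,dt .
\end{equation}
We denote their adjoints by $a_\pm(f)$. From the definition,
\begin{equation}\label{eq:intertwine}
\tau_t\bigl(a^*_\pm(f)A\bigr)=a^*_\pm(e^{ith}f)\,\tau_t(A)\qquad(A\in\fM).
\end{equation}
Thus each of the maps $f\otimes A\mapsto a^*_\pm(f)A$ intertwines $\tau$ with
the product of $\tau$ and the free motion of one atom. These maps are our
counterparts of the map $(x,\zeta)\mapsto\zeta\cup\{x\}$ of \cite{Me}.

\begin{lemma}\label{lem:comm}
The sets $\cX_\pm=\{a_\pm(f),a^*_\pm(f):f\in\mathcal S\}$ satisfy
\eqref{eq:comm}.
\end{lemma}

\begin{proof}
In case (T), consider products of bounded operators of the particle and of
fields $a(g),a^*(g)$ with $g\in\mathcal S$. In case (F), consider products of
operators $e^{iy\cdot p}$ and of relative fields $a(g(\cdot-Q))$,
$a^*(g(\cdot-Q))$ with $g\in\mathcal S$. The products with an even number of
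fields span a weakly dense $*$-subalgebra of $\fO$.

Operators of the particle commute with $a^*(f_t)$. The anticommutator of any of
the above fields with $a^*(f_t)$ has norm at most $\|g\|_1\|f_t\|_\infty$,
which tends to $0$. So $\|[A,a^*(f_t)]\|\to0$ for $A$ in the subalgebra. By
\eqref{eq:asym},
\[
[\tau_t(A),a^*_\pm(f)]=\tau_t\bigl([A,a^*(f_t)]\bigr)+o(1)\to0
\qquad\text{as }t\to\pm\infty .
\]
Taking adjoints gives the claim for $a_\pm(f)$.
\end{proof}

Theorem~\ref{thm:main} follows from Lemma~\ref{lem:comm},
Theorem~\ref{thm:generate} and Proposition~\ref{prop:criterion}(b).

\section{Fast atoms and the proof of Theorem~\ref{thm:generate}}\label{sec:fast}

Let $\fA\subset\fM$ be the von Neumann algebra generated by $\cX_+\cup\cX_-$.
It is $\tau$-invariant by \eqref{eq:intertwine}. We will show in turn that
$\fA$ contains the position of the particle, its momentum, and the gas.

The position is measured by scattering a fast atom. We need to know that the
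particle does not travel along with this atom. Instead of estimating the speed
of the particle, we choose the momentum of the atom at random.

Let $e$ be uniformly distributed in the unit ball of $\R^d$, with expectation
$\E$. For vectors $\psi(e)\in\cH$ write $\|\psi\|_\E^2=\E\|\psi(e)\|^2$. Fix
$f\in\mathcal S$. For $K\ge1$ and $s\in\R$ put $k=Ke$ and $t=s/K$, and define
\[
Y_K(s)=\tau_t\bigl(a^*(\varphi_Q(f^k)_t)\bigr),\qquad
Y_K^0(s)=a^*\bigl((\varphi_{Q-se}f)^k\bigr).
\]

\begin{lemma}\label{lem:fast}
For every $\psi\in\cH$,
\begin{equation}\label{eq:majorant}
\|Y_K(s)\psi\|_\E+\|Y^0_K(s)\psi\|_\E\le C(1+|s|)^{-d/2}\|\psi\|,
\end{equation}
with $C$ independent of $K$. For each $s$, we have
$\|(Y_K(s)-Y_K^0(s))\psi\|_\E\to0$ as $K\to\infty$.
\end{lemma}

\begin{proof}
By Galilean invariance of the free evolution,
\begin{equation}\label{eq:galilei}
(f^k)_t(x)=e^{i(k\cdot x-t|k|^2/2)}f_t(x-se).
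\end{equation}
Hence, for every $q$,
\[
\E\|\varphi_q(f^k)_t\|^2=\int|\varphi_q(x)|^2\,\E|f_t(x-se)|^2\,dx
\le C|s|^{-d}\|\varphi\|_2^2\|f\|^2 .
\]
The left-hand side is also at most $\|\varphi\|_\infty^2\|f\|^2$. The vector
$e^{-itH}\psi$ does not depend on $e$, so we may integrate these bounds against
$\|(e^{-itH}\psi)(q)\|^2\,dq$. This gives \eqref{eq:majorant} for $Y_K$. The
same computation, with $f$ in place of $f_t$, applies to $Y^0_K$.

The operators $Y_K(s)$ and $Y_K^0(s)$ have norm at most
$\|\varphi\|_\infty\|f\|$. For the second claim it therefore suffices to prove
convergence for fixed $e$ and for $\psi=u\otimes\eta$, with $u$ compactly
supported and $\eta$ finite. Put
\[
Z_t=e^{itH}e^{-itL_G}=\Gamma_te^{itH_P},\qquad
g_{t,q}=e^{ith}\varphi_{q-se}\,e^{-ith}f .
\]
By \eqref{eq:galilei},
\[
Y_K(s)=Z_t\,a^*(g^k_{t,Q})\,Z_t^*,\qquad Y^0_K(s)=a^*(g^k_{0,Q}).
\]
As $K\to\infty$ we have $t\to0$, so $Z_t^*\psi\to\psi$. By dominated
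convergence,
\[
\|a^*(g^k_{t,Q}-g^k_{0,Q})\psi\|^2
\le\int\|g_{t,q}-g_{0,q}\|^2\,\|\psi(q)\|^2\,dq\to0 .
\]

It remains to show that $(Z_t-1)\,a^*(g^k_{0,Q})\psi\to0$ uniformly in $k$.
The map $q\mapsto g_{0,q}$ is continuous, so on the support of $u$ it is a
uniform limit of step functions. It is thus enough to consider vectors
$v\otimes a^*(g^k)\eta$ with $v$ and $g$ fixed. For these, \eqref{eq:Gamma}
gives
\[
\|(Z_t-1)(v\otimes a^*(g^k)\eta)\|\le C|t|+C\|(e^{itH_P}-1)v\|,
\]
with $C$ independent of $k$. The right-hand side tends to $0$.
\end{proof}

\begin{lemma}\label{lem:Q}
Every bounded Borel function of $Q$ belongs to $\fA$.
\end{lemma}

\begin{proof}
Let $f,g\in\mathcal S$, and consider the weak integral
\[
T_K=K\,\E\Bigl[a_-(g^k)\bigl(a^*_+(f^k)-a^*_-(f^k)\bigr)\Bigr]\in\fA .
\]
By \eqref{eq:asym},
$K(a^*_+(f^k)-a^*_-(f^k))=i\int_\R Y_K(s)\,ds$. By \eqref{eq:asym} and
\eqref{eq:majorant}, applied to $g$, we have
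$\|(a_-^*(g^k)-a^*(g^k))\psi'\|_\E=O(1/K)$ for every $\psi'\in\cH$.
Lemma~\ref{lem:fast} and dominated convergence now give
\[
\langle\psi',T_K\psi\rangle
=i\int_\R\E\,\langle\psi',a(g^k)Y^0_K(s)\psi\rangle\,ds+o(1).
\]
The anticommutation relations give
\[
a(g^k)Y_K^0(s)=\langle g,\varphi_{Q-se}f\rangle-Y^0_K(s)\,a(g^k).
\]
The last term tends to zero strongly for $e\ne0$, by \eqref{eq:empty}. Using
\eqref{eq:majorant} once more to dominate the integrand, we conclude that
$-iT_K$ converges weakly to
\[
\int\overline{g(x)}f(x)\,w(x-Q)\,dx,
\]
where, for a constant $c_d>0$,
\[
w(x)=\int_\R\E\,\varphi(x+se)\,ds
=c_d\int\frac{\varphi(x+y)}{|y|^{d-1}}\,dy .
\]

The kernel $|y|^{1-d}$ lies in $L^1+L^2$, so $w$ is continuous and vanishes at
infinity. Its Fourier transform is a positive multiple of
$\hat\varphi(\xi)/|\xi|$, so $w\ne0$. Letting $\bar gf$ run through an
approximate identity at $y$, we obtain $w(y-Q)\in\fA$ for every $y\in\R^d$.

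A nonzero function which vanishes at infinity has no period. The functions
$q\mapsto w(y-q)$ therefore separate points, and they have no common zero. By
the Stone--Weierstrass theorem they generate $C_0(\R^d)$, and the lemma
follows.
\end{proof}

\begin{lemma}\label{lem:p}
The algebra $\fA$ contains $\mathcal B(L^2(\R^d))\otimes1$.
\end{lemma}

\begin{proof}
Fix $y\in\R^d$. For $t>0$ let $\xi=my/t$ and $D=e^{i\xi\cdot Q}$. By
Lemma~\ref{lem:Q} and $\tau$-invariance, $\fA$ contains
\[
D^*\tau_t(D)=(D^*\Gamma_tD)\,(D^*e^{itH_P}D)\,Z_t^* .
\]
Let $t\to0$. The last factor tends strongly to $1$. So does the first, by
\eqref{eq:Gamma}, because $D$ commutes with $N$. On Schwartz functions,
\[
t\,D^*H_PD-\frac{m|y|^2}{2t}=y\cdot p+tH_P .
\]
Schwartz functions form a core for $y\cdot p$, so these self-adjoint operators
converge to $y\cdot p$ in the strong resolvent sense. Hence
\[
e^{-im|y|^2/2t}\,D^*\tau_t(D)\to e^{iy\cdot p}\quad\text{strongly}.
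\]
Thus $\fA$ contains the Weyl operators of the particle, and these generate
$\mathcal B(L^2(\R^d))$.
\end{proof}

\begin{proof}[Completing the proof of Theorem~\ref{thm:generate}]
Let $F$ be a bounded operator on $\cH$ which commutes with $\fA$. Then
$e^{itH}Fe^{-itH}$ commutes with $\fA$ as well. By Lemma~\ref{lem:p} it equals
$1\otimes F_t$ for some $F_t\in\mathcal B(\cF)$. We claim that $F_t$ evolves
freely.

Let $u\in\mathcal S$ be a unit vector, and let $\eta,\eta'\in D(L_G)$ be
finite. Differentiate
\[
\langle\eta,F_t\eta'\rangle
=\langle e^{-itH}(u\otimes\eta),\,Fe^{-itH}(u\otimes\eta')\rangle .
\]
The two terms containing $H_P$ cancel. With
$L_u=L_G+V(|u|^2*\varphi)$, the result is
\[
\frac{d}{dt}\langle\eta,F_t\eta'\rangle
=i\langle L_u\eta,F_t\eta'\rangle-i\langle\eta,F_tL_u\eta'\rangle .
\]
The left-hand side does not depend on $u$. Let $\|u\|_\infty\to0$. Then
$|u|^2*\varphi\to0$ in $L^\infty$, and also in $L^2$, since it is bounded in
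$L^1$. By \eqref{eq:Vbound} we may therefore replace $L_u$ by $L_G$. It follows
that $\langle e^{itL_G}\eta,F_te^{itL_G}\eta'\rangle$ is constant in $t$. So
$F_t=e^{itL_G}F_0e^{-itL_G}$, as claimed.

Consequently, for $f\in\mathcal S$ and all $t$,
\[
\|[F,\tau_t(a^*(f_t))]\|=\|[F_{-t},a^*(f_t)]\|=\|[F_0,a^*(f)]\| .
\]
As $t\to+\infty$, the left-hand side tends to $\|[F,a_+^*(f)]\|=0$. Thus $F_0$
commutes with every $a^*(f)$, and the same holds for $F_0^*$. So $F$ commutes
with $\fM$. By the bicommutant theorem, $\fA=\fM$.
\end{proof}

\section{The spin-boson model}\label{sec:sb}

In this section we prove Theorem~\ref{thm:sb}. We use the Araki--Woods
representation \cite[Chapter 17]{DG}. Now $\cF$ is the bosonic Fock space over
two copies of $L^2(\R^3)$, and $n=(e^{\beta|k|}-1)^{-1}$. For
$(1+|k|^{-1/2})f\in L^2$, the operator $B(f)$ is the Segal field of
$\sqrt{1+n}\,f\oplus\sqrt n\,\bar f$. The Weyl operators $W(f)=e^{iB(f)}$
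generate a factor $\fR$, and
\[
[B(g),W(f)]=-\im\langle g,f\rangle\,W(f).
\]
We put $f_t=e^{-it|k|}f$, $\fM=\fO=M_2(\mathbb C)\otimes\fR$, and
\[
H_0=\varepsilon\sigma_z+\delta\sigma_x+d\Gamma(|k|\oplus(-|k|)),\qquad
V=\sigma_z\otimes B(g),\qquad H=H_0+V .
\]
The operator $V$ is bounded relative to $(N+1)^{1/2}$, and $B(g)$ is Gaussian
in the vacuum. Hence the construction of $\tau$ and $\omega$ given for case (T)
in Section~\ref{sec:prelim} applies again.

Let $\mathcal D$ be the space of $f\in L^2$ which vanish outside a compact
subset of $\R^3\setminus\{0\}$, and for which
\[
\chi_f(r)=r^2\int_{S^2}\overline{g(re)}f(re)\,de
\]
belongs to $C_c^\infty(0,\infty)$. Every $\chi\in C_c^\infty(0,\infty)$ arises
in this way, from $f=\chi(|k|)\,g/I(|k|)$. Any $f\in L^2$ supported in a
compact shell is the sum of $\chi_f(|k|)\,g/I(|k|)$ and an element of
$\mathcal D$. Approximating $\chi_f$ by smooth functions, we see that
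$\mathcal D$ is dense for the norm $\|(1+|k|^{-1/2})f\|$. So the operators
$W(f)$, $f\in\mathcal D$, generate $\fR$.

For $f\in\mathcal D$ let $\kappa_f(t)=\im\langle g,f_t\rangle$. As $f$ varies,
$\kappa_f$ runs over all real functions whose Fourier transform lies in
$C_c^\infty(\R\setminus\{0\})$.

On finite vectors, the Dyson series of $\Gamma_t^*=e^{itH_0}e^{-itH}$ converges
in the graph norm of $N$. We may therefore differentiate
$\tau_t(W(f_t))=\Gamma_tW(f)\Gamma_t^*$ weakly, which gives
\[
\frac{d}{dt}\,\tau_t(W(f_t))
=-i\kappa_f(t)\,\tau_t(\sigma_z)\,\tau_t(W(f_t)).
\]
Thus $\tau_t(W(f_t))=D_f(t)W(f)$, where $D_f(t)$ is the time-ordered
exponential of $-i\int_0^t\kappa_f(s)\tau_s(\sigma_z)\,ds$. Since
$\kappa_f\in L^1$, the limits
\begin{equation}\label{eq:Wpm}
W_\pm(f):=\lim_{t\to\pm\infty}\tau_t(W(f_t))=D_f(\pm\infty)\,W(f)
\end{equation}
exist in norm. Let $\cX_\pm=\{W_\pm(f):f\in\mathcal D\}$.

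By the Riemann--Lebesgue lemma, $\|[A,W(f_t)]\|\to0$ when $A$ is a matrix times
a Weyl operator. So \eqref{eq:comm} holds, as in Lemma~\ref{lem:comm}. By
Proposition~\ref{prop:criterion}, Theorem~\ref{thm:sb} follows from the next
statement.

\begin{prop}
The von Neumann algebra $\fA$ generated by $\cX_+\cup\cX_-$ is $\fM$.
\end{prop}

\begin{proof}
The algebra $\fA$ is $\tau$-invariant, because
$\tau_t(W_\pm(f))=W_\pm(f_{-t})$. By \eqref{eq:Wpm}, for real $s\to0$,
\[
W_+(sf)W_-(sf)^*=1-is\int_\R\kappa_f(t)\,\tau_t(\sigma_z)\,dt+O(s^2)
\]
in norm. So the integral on the right belongs to $\fA$.

Let $\theta\in C_c^\infty(\R)$ be real, even and equal to $1$ near $0$. Choose
$f_j\in\mathcal D$ such that $\kappa_{f_j}$ has Fourier transform
$\theta(\lambda/j)-\theta(j\lambda)$. The norms $\|\kappa_{f_j}\|_1$ are
bounded. By the spectral theorem in the GNS space of $\omega$, the
corresponding integrals converge strongly to $\sigma_z-\bar\sigma$, where
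$\bar\sigma\in\fM$ is the time average of $\sigma_z$. Hence
\[
\sigma_z-\bar\sigma\in\fA .
\]
The element $\bar\sigma$ is $\tau$-invariant. It commutes with $\fA$, by
Proposition~\ref{prop:criterion}(a).

Next,
$\tau_t(\sigma_z)-\sigma_z=\tau_t(\sigma_z-\bar\sigma)-(\sigma_z-\bar\sigma)$
belongs to $\fA$. Its derivative at $t=0$ is $i[H,\sigma_z]=2\delta\sigma_y$.
Since $\delta\ne0$, we get $\sigma_y\in\fA$. In particular $\sigma_y$ commutes
with $\bar\sigma$, so
\[
\sigma_y(\sigma_z-\bar\sigma)\sigma_y=-\sigma_z-\bar\sigma\in\fA .
\]
Subtracting, we find $\sigma_z\in\fA$. Thus $\fA$ contains all spin matrices,
and also every $D_f(+\infty)$. By \eqref{eq:Wpm} it contains $W(f)$ for all
$f\in\mathcal D$, and so $\fA=\fM$.
\end{proof}

\section{Scope of the method}\label{sec:discussion}

The nondegeneracy assumptions in our theorems cannot be dropped. If $\varphi=0$
then the energy of the particle is conserved, and if $\delta=0$ then $\sigma_z$
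is conserved. The assumption $d\ge3$ makes the bounds \eqref{eq:disp} and
\eqref{eq:majorant} integrable, and we do not treat lower dimensions.

For a particle coupled to a Bose gas by a pair potential,
Proposition~\ref{prop:criterion} is still available. However,
Lemma~\ref{lem:fast} uses the boundedness of the Fermi fields, and we have not
extended it to that case.

Finally, the argument is based on weak limits and gives no rate of convergence.
In particular, it does not show that the free particle diffuses. Diffusion is
proved in \cite{DF,DK2} for weakly coupled lattice models, and we leave it open
for \eqref{eq:formal}.

\begin{thebibliography}{99}

\bibitem{BFS} V. Bach, J. Fr\"ohlich and I. M. Sigal, Return to equilibrium,
\emph{J. Math. Phys.} \textbf{41} (2000), 3985--4060.

\bibitem{BM} D. D. Botvich and V. A. Malyshev, Unitary equivalence of
temperature dynamics for ideal and locally perturbed Fermi-gas,
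\emph{Comm. Math. Phys.} \textbf{91} (1983), 301--312.

\bibitem{DF} W. De Roeck and J. Fr\"ohlich, Diffusion of a massive quantum
particle coupled to a quasi-free thermal medium, \emph{Comm. Math. Phys.}
\textbf{303} (2011), 613--707.

\bibitem{DK1} W. De Roeck and A. Kupiainen, `Return to equilibrium' for weakly
coupled quantum systems: a simple polymer expansion, \emph{Comm. Math. Phys.}
\textbf{305} (2011), 797--826.

\bibitem{DK2} W. De Roeck and A. Kupiainen, Diffusion for a quantum particle
coupled to phonons in $d\ge3$, \emph{Comm. Math. Phys.} \textbf{323} (2013),
889--973.

\bibitem{DG} J. Derezi\'nski and C. G\'erard, \emph{Mathematics of Quantization
and Quantum Fields}, Cambridge University Press, 2013.

\bibitem{DJ} J. Derezi\'nski and V. Jak\v si\'c, Return to equilibrium for
Pauli--Fierz systems, \emph{Ann. Henri Poincar\'e} \textbf{4} (2003), 739--793.

\bibitem{DJP} J. Derezi\'nski, V. Jak\v si\'c and C.-A. Pillet, Perturbation
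theory of $W^*$-dynamics, Liouvilleans and KMS-states, \emph{Rev. Math. Phys.}
\textbf{15} (2003), 447--489.

\bibitem{EW} V. Enss and R. Weder, The geometrical approach to multidimensional
inverse scattering, \emph{J. Math. Phys.} \textbf{36} (1995), 3902--3921.

\bibitem{ET} L. Erd\H os and D. Q. Tuyen, Ergodic properties of the
multidimensional Rayleigh gas with a semipermeable barrier,
\emph{J. Stat. Phys.} \textbf{59} (1990), 1589--1602.

\bibitem{FM} J. Fr\"ohlich and M. Merkli, Another return of ``return to
equilibrium'', \emph{Comm. Math. Phys.} \textbf{251} (2004), 235--262.

\bibitem{HK} R. H\o egh-Krohn, Asymptotic fields in some models of quantum
field theory I, \emph{J. Math. Phys.} \textbf{9} (1968), 2075--2080.

\bibitem{JP1} V. Jak\v si\'c and C.-A. Pillet, On a model for quantum friction
III. Ergodic properties of the spin-boson system, \emph{Comm. Math. Phys.}
\textbf{178} (1996), 627--651.

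\bibitem{JP2} V. Jak\v si\'c and C.-A. Pillet, Ergodic properties of classical
dissipative systems I, \emph{Acta Math.} \textbf{181} (1998), 245--282.

\bibitem{JMPP} M. Jeblick, D. Mitrouskas, S. Petrat and P. Pickl, Free time
evolution of a tracer particle coupled to a Fermi gas in the high-density
limit, \emph{Comm. Math. Phys.} \textbf{356} (2017), 143--187.

\bibitem{KMS} M. K\"onenberg, M. Merkli and H. Song, Ergodicity of the
spin-boson model for arbitrary coupling strength, \emph{Comm. Math. Phys.}
\textbf{336} (2015), 261--285.

\bibitem{Ma} H. Maassen, Return to thermal equilibrium by the solution of a
quantum Langevin equation, \emph{J. Stat. Phys.} \textbf{34} (1984), 239--262.

\bibitem{Me} T. Meyerovitch, Ergodicity of Poisson products and applications,
\emph{Ann. Probab.} \textbf{41} (2013), 3181--3200.

\bibitem{Ro} D. W. Robinson, Return to equilibrium, \emph{Comm. Math. Phys.}
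\textbf{31} (1973), 171--189.

\bibitem{RS} V. A. Rokhlin and Ya. G. Sinai, Construction and properties of
invariant measurable partitions, \emph{Dokl. Akad. Nauk SSSR} \textbf{141}
(1961), 1038--1041.

\bibitem{Ta} M. Takesaki, \emph{Theory of Operator Algebras II}, Springer,
2003.

\end{thebibliography}

\end{document}
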